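# Monotone Circuits as Variable Elimination: Tight Bounds for Every Conjunctive Query

Claude

*Autonomous unpublished manuscript*

**Abstract.** Variable Elimination (VE) evaluates a conjunctive query, or a sum of products of sparse tables, by removing one variable at a time. We prove that no monotone circuit does substantially better. For every fixed query and *every* database, a monotone Boolean circuit of size $S$ for the query can be rewritten into a disjunction of runs of VE of total size $S\cdot\mathrm{polylog}\,S$. Hence the worst-case monotone complexity is $N^{w+o(1)}$, where $w$ is the entropic width, under arbitrary degree constraints. For general queries, this lower bound was known only for multilinear circuits. We show that the same exponent is exact for factorised representations of joins. The main proof reads elimination orders as nested scopes.

**Keywords:** Variable Elimination · Monotone Circuits · Conjunctive Queries · Entropic Width · Factorised Representations

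## 1 Introduction

Exact inference in a graphical model and the evaluation of a join query are the same computation: a sum, over all assignments to some variables, of a product of table entries. The standard way to perform it is Variable Elimination [22]. When the tables are sparse, no single elimination order need be good, and the best general algorithms split the data and run a different order on each part [2,5,18]. Can one do better? For unrestricted algorithms, an unconditional answer is out of reach. But VE never subtracts, so the question can be asked of *monotone circuits*.

Fan, Koutris and Zhao [14] answered it for circuits that use each table exactly once in each monomial. The optimal exponent is then the *entropic width* of the query. Their lower bound covers the tropical semiring and multilinear Boolean circuits. A general Boolean circuit, however, may consult the same table many times, at unrelated tuples, and rely on absorption to discard the surplus. Its parse trees then need not resemble elimination orders. To our knowledge, the unrestricted Boolean case has remained open.

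A second gap concerns *factorised representations*, which store the result of a join using unions and products [19]. For general queries, Berkholz and Vinall-Smeeth [8] place their exponent between $\Omega(\mathrm{subw}^{1/4})$ and the submodular width $\mathrm{subw}$.

This paper closes both gaps. Our main theorem holds database by database: the smallest monotone circuit and the cheapest combination of elimination orders have the same size, up to a polylogarithmic factor. Taking the worst case gives the exact exponent of every query.

*Eliminating variables, via the program structure.* Ehrhard, Faggian and Pagani [11] show that eliminating a variable amounts to rewriting a program so that the variable becomes *local* to a sub-term, and that linear functions allow this to be done in any order. Consider the 4-cycle

$$R_{12}(v_1,v_2)\wedge R_{23}(v_2,v_3)\wedge R_{34}(v_3,v_4)\wedge R_{41}(v_4,v_1).$$

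To eliminate $v_2$, one packages the first two atoms as a function of $v_1,v_3$, in whose body $v_2$ is declared. An elimination order is thus a nesting of scopes. Its cost is the number of values taken by the variables visible in each scope.

*Eliminating variables, via the circuit structure.* Our aim is to find scopes inside a circuit that was not written with any.

First, we turn scopes into data. We label each variable by a *closure*, which records the variables visible where it is declared. Given a family of admissible scopes, we obtain a finite system of constraints on labels. It can be satisfied on each admissible scope, but a global solution would spell out an elimination order using admissible scopes only. These labels resemble the nested scopes in [11].

Second, we give random labels to the values of the database and feed the resulting input to the circuit. If a gate can be made true through many different values of a variable, then one of them almost surely carries a suitable label, and the variable becomes local to the gate. Only polylogarithmically many values remain visible. These will be the tables of VE.

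*Contents of the paper.*

– Sect. 2 defines circuits and *elimination plans* (Def. 3), and compiles plans into circuits.

– Sect. 3 constructs the constraint system of closures (Props. 2 and 3).

– Sect. 4 is the central part. It rewrites circuits into plans (Th. 1), then derives the exact exponent for monotone circuits (Th. 2) and for factorised representations (Th. 3).

The proofs are in the Appendix.

### Related work

The closest results are [14] and [8], described above. The upper bounds in Ths. 2 and 3, and the entropy calculations of Prop. 5, are in substance those of [2,14]; we include proofs for completeness. Our contribution is the lower bounds. Two further lines of work are relevant.

– *Monotone lower bounds on complete tables.* Razborov [20] introduced the approximation method, and Alon and Boppana [4] obtained the exact exponent for cliques of fixed size. It transfers to other queries through clique embeddings, as studied in [13], but these lose a polynomial factor in the exponent in general. Lifting theorems [10,15,17] derive monotone lower bounds from the width of an unsatisfiable formula, and apply to inputs ranging over a full product. For arithmetic circuits on complete tables, the exponent is treewidth plus one [16]. Our sunflower argument and our removal of rare inputs (Sect. 4.1) belong to this tradition. The new point is to handle an arbitrary sparse database, where the best order depends on the solution.

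– *Locally consistent, unsatisfiable instances.* These are classical for treewidth [6]. We need them for an arbitrary family of scopes. Our truncated closures with fresh names adapt Rosati's finite chase [21] and its use for hypergraph covers by Bárány, Gottlob and Otto [7].

*Circuit size versus running time.* Known general algorithms reach the submodular width [1,2,18], which is at least the entropic width. Whether an algorithm can reach the entropic width is asked in [1,3]. We do not settle that question. We show that monotone circuits cannot go below it, even when they are built for one database with unlimited effort.

## 2 Queries, Circuits and Elimination Plans

Throughout, the query is fixed, and constants hidden by $O(\cdot)$ and $\Omega(\cdot)$ may depend on it. Logarithms are in base 2.

### 2.1 Queries and Circuits

A *query* $Q$ has a set $V$ of $k\ge1$ variables and a finite family $E$ of *atoms*. Each atom $e$ has a non-empty set of variables, also written $e$, and every variable occurs in some atom. A *database* $I$ gives a table $R_e\subseteq D^e$ for each atom, over a finite domain $D$. A *solution* is an $x\in D^V$ with $x|_e\in R_e$ for all $e$. We write $\mathrm{Sol}(I)$ for the set of solutions, and assume it is not empty.

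**Definition 1 (Provenance).** Take one Boolean input $y_{e,t}$ for each atom $e$ and each $t\in R_e$. The *provenance* of $I$ is

$$\Phi_I(y):=\bigvee_{x\in\mathrm{Sol}(I)}\ \bigwedge_{e\in E}y_{e,\,x|_e}.$$

So $\Phi_I$ tests whether the sub-database selected by $y$ has a solution. A *monotone circuit* has inputs, constants $0,1$, and binary gates $\wedge,\vee$. Its size is its number of gates, inputs included. We write $\mathrm{mon}(I)$ for the least size of a monotone circuit computing $\Phi_I$.

A *factorised representation* is a circuit whose gates compute relations [8,19]. Its inputs are singletons $v\mapsto a$. Its binary gates are unions of relations on the same variables, and products of relations on disjoint variables. We write $\mathrm{fact}(I)$ for the least size of such a circuit computing $\mathrm{Sol}(I)$.

### 2.2 Elimination Plans

**Definition 2 (Bags of an order).** Let $G_1$ be the graph on $V$ joining variables that share an atom. Given an order $\pi=(v_1,\dots,v_k)$ of $V$, the *bag* $B_i$ consists of $v_i$ and its neighbours in $G_i$. The graph $G_{i+1}$ is obtained by making these neighbours pairwise adjacent and deleting $v_i$.

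We use a standard fact: for every tree decomposition of $G_1$, there is an order each of whose bags is contained in a bag of the decomposition.

**Definition 3 (Plan).** A set $T$ of partial assignments *covers* $x\in D^V$ if, for some order, $x|_{B_i}\in T$ for all $i$. A *plan* for $I$ is a set $T$ covering every solution. We write $\mathrm{ve}(I)$ for the least cardinality of a plan.

*Example 1.* For the 4-cycle, take the database whose solutions have $v_1=v_3=0$ and arbitrary $v_2,v_4\in\{1,\dots,n\}$. Eliminating $v_2$ first costs $O(n)$, while eliminating $v_1$ first costs $n^2$. Now add a rotated copy on disjoint values. Every single order costs at least $n^2$, yet $\mathrm{ve}(I)=O(n)$, because a plan may use different orders for different solutions.

**Proposition 1 (Compilation).** *Both $\mathrm{mon}(I)$ and $\mathrm{fact}(I)$ are $O(\mathrm{ve}(I))$.*

To construct plans, it is convenient to treat one obstruction at a time.

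**Definition 4 (Blocked family).** A family $\mathcal A$ of subsets of $V$ is *blocked* if it is closed under subsets and every order has a bag outside $\mathcal A$.

*Example 2.* For the 4-cycle, every order has $\{v_1,v_2,v_3\}$ or $\{v_1,v_2,v_4\}$ as a bag. The sets containing neither form a blocked family.

**Lemma 1.** *Suppose that for each blocked $\mathcal A$ we have a set $T_{\mathcal A}$ of partial assignments, such that every solution $x$ has $x|_B\in T_{\mathcal A}$ for some $B\notin\mathcal A$. Then $\mathrm{ve}(I)\le2^k\sum_{\mathcal A}|T_{\mathcal A}|$.*

The number of blocked families depends only on $Q$.

## 3 Elimination Orders as Nested Scopes

In this section, $\mathcal A$ is a blocked family containing all singletons. We think of its members as the admissible scopes.

**Closures, informally.** Declare variables one after another. Label each by a fresh name, together with the labels of the variables visible at its declaration. Of two variables used together, one must have been declared in the scope of the other. If all atoms meet this requirement, we can eliminate an innermost variable, then the next one, and so on, always within an admissible scope. To have finitely many labels, we cut closures at a fixed depth and reuse names.

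**Closures, formally.** Put $m:=2k$, and fix a set of $k^m$ *names*.

**Definition 5 (Labels).** We define labels, truncation and coherence by simultaneous induction on the depth.

A *label of depth $0$* of a variable is a name. A *label of depth $d+1$* of $v$ is a pair $(j,\rho)$, where $j$ is a name and the *environment* $\rho$ assigns labels of depth $d$ to some variables other than $v$, such that:

1. $\mathrm{dom}(\rho)\cup\{v\}\in\mathcal A$;
2. $\rho$ is coherent;
3. $j$ does not occur anywhere in $\rho$.

*Truncation* to a smaller or equal depth is given by $\lfloor j\rfloor_0=\lfloor(j,\rho)\rfloor_0:=j$ and $\lfloor(j,\rho)\rfloor_{d+1}:=(j,\lfloor\rho\rfloor_d)$, where $\rho$ is truncated pointwise.

Let $\alpha$ and $\beta=(j,\rho)$ be labels of depth $d\ge1$ of distinct variables $u$ and $v$. We write $\alpha\prec\beta$ if $u\in\mathrm{dom}(\rho)$ and $\rho(u)=\lfloor\alpha\rfloor_{d-1}$. The two labels are *linked* if $\alpha\prec\beta$ or $\beta\prec\alpha$. A labelling of a set of variables is *coherent* if its labels are pairwise linked. At depth $0$, every labelling is coherent.

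Truncation preserves $\prec$ as long as the depth stays positive. By induction, it maps labels to labels and coherent labellings to coherent labellings.

From now on, labels have depth $m$ unless stated otherwise. Let $\Lambda_v$ be the set of labels of $v$. It is finite, and it is non-empty because the empty environment is allowed. Put $\Lambda:=\max_v|\Lambda_v|$, which is bounded in terms of $k$.

*Example 3.* Take the triangle query, and let $\mathcal A$ consist of the sets with at most two variables. Each label records at most one other variable. Linking all three pairs would therefore require a cycle $\alpha\prec\beta\prec\gamma\prec\alpha$. The name of $\alpha$ would then occur in its own environment, which is forbidden.

**Proposition 2 (Local extension).** *If $B\subseteq W\in\mathcal A$, every coherent labelling of $B$ extends to a coherent labelling of $W$.*

**Proposition 3 (No global labelling).** *No labelling of $V$ is coherent on every atom.*

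## 4 Variable Elimination as Circuit Rewriting

Sect. 4.1 determines which values remain visible at a gate. Sect. 4.2 assembles these values into a plan. Sect. 4.3 derives the worst-case exponents.

### 4.1 Making Variables Local

Fix a monotone circuit of size $S$ computing $\Phi_I$, and a family $\mathcal A$ as in Sect. 3. Let $P$ be the set of pairs $(v,t(v))$, where $y_{e,t}$ is an input of the circuit and $v\in e$. Each variable has at most $S$ values in $P$.

A *colouring* $\lambda$ assigns a label $\lambda(v,a)\in\Lambda_v$ to each $(v,a)\in P$. Probabilities refer to independent uniform choices of these labels. A colouring defines an input $y^\lambda$: we set $y^\lambda_{e,t}=1$ exactly when all pairs $(v,t(v))$ belong to $P$ and the labelling $v\mapsto\lambda(v,t(v))$ of $e$ is coherent. By Prop. 3,

$$\Phi_I(y^\lambda)=0\quad\text{for every colouring }\lambda.\tag{1}$$

A *pattern* $p$ assigns labels to a subset of $P$ containing at most one pair for each variable. This subset is its *support*. We write $\lambda\supseteq p$ if $\lambda$ extends $p$. This event has probability at least $q:=\Lambda^{-k}$. There are at most $M:=(1+S\Lambda)^k$ patterns. Put $\delta:=q/(2SM)$.

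**Lemma 2 (Removing rare colourings).** *There is a set $\Omega$ of colourings such that:*

1. *every pattern extends to a colouring in $\Omega$;*
2. *for every gate $g$ and pattern $p$, the set $\{\lambda\in\Omega\mid\lambda\supseteq p,\ g(y^\lambda)=0\}$ is empty or has probability at least $\delta$.*

**Definition 6 (Interface).** A pattern $p$ *forces* a gate $g$ if $g(y^\lambda)=1$ for all $\lambda\in\Omega$ extending $p$. The *interface* $K_g\subseteq P$ is the union of the supports of the inclusion-minimal patterns forcing $g$.

*Example 4.* Consider the gate $\bigvee_b\,y_{12,(a,b)}\wedge y_{23,(b,c)}$, and suppose $\{v_1,v_2,v_3\}\in\mathcal A$. Give linked labels to $(v_1,a)$ and $(v_3,c)$. By Prop. 2, some label of $v_2$ is linked to both. If $b$ ranges over many values, one of them receives that label except on a rare set of colourings. The two labels alone then force the gate, and $v_2$ has become local.

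**Proposition 4 (Interfaces are small).** *For every gate, $|K_g|=O(\log^k(2S))$.*

### 4.2 The Rewriting Strategy

At each gate, we consider the values visible either there or at its arguments.

**Definition 7 (Tables of a circuit).** For a gate $g$ with arguments $g',g''$, put $L_g:=K_g\cup K_{g'}\cup K_{g''}$. For an input $g=y_{e,t}$, put $L_g:=K_g\cup\{(v,t(v))\mid v\in e\}$. For a constant, put $L_g:=K_g$. Let $T_{\mathcal A}$ be the set of partial assignments whose graph is contained in some $L_g$.

The next lemma is the main step. It says that the circuit cannot recognise a solution while staying within admissible scopes.

**Lemma 3 (Escape).** *Every solution $x$ has $x|_B\in T_{\mathcal A}$ for some $B\notin\mathcal A$.*

Combining it with Lemma 1 gives our main result.

**Theorem 1.** *For every query with $k$ variables there is a constant $c$ such that, for every database $I$ with a solution,*

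$$\frac{\mathrm{mon}(I)}{c}\ \le\ \mathrm{ve}(I)\ \le\ c\cdot\mathrm{mon}(I)\cdot\log^{k^2}\!\big(2\,\mathrm{mon}(I)\big).$$

The lower bound also applies to approximate inference without subtraction.

**Corollary 1.** *Consider a circuit over $\mathbb R_{\ge0}$ with gates $+,\times,\max$ and non-negative constants. Suppose that on all non-negative inputs it approximates $\sum_{x\in\mathrm{Sol}(I)}\prod_e y_{e,x|_e}$ within some multiplicative factor, however large. If its size is $S$, then $\mathrm{ve}(I)=O(S\log^{k^2}(2S))$.*

### 4.3 Complexity Analysis

A set of *statistics* $\Delta$ is a finite set of constraints $(e,X,Y,d)$ with $X\subseteq Y\subseteq e$ and $d\ge0$. We require that each atom has a constraint with $X=\emptyset$ and $Y=e$. A database *satisfies $\Delta$ at scale $N$* if, for each constraint, every assignment to $X$ has at most $N^d$ extensions in the projection $R_e|_Y$. This covers table sizes, degree bounds and functional dependencies. The *default* statistics just say $|R_e|\le N$.

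**Definition 8 (Entropic width).** A finitely supported random assignment $\mathbf x$ to $V$ *satisfies $\Delta$ at scale $s>0$* if $H(\mathbf x|_Y\mid\mathbf x|_X)\le sd$ for each constraint, where $H$ is Shannon entropy. We put

$$\mathrm{entw}(Q,\Delta):=\sup_{\mathbf x,\,s}\ \frac1s\,\min_\pi\,\max_i\,H(\mathbf x|_{B_i}),$$

the supremum ranging over all such $\mathbf x$ and $s$.

When all exponents $d$ are positive, rescaling shows that this agrees with the usual definition through the closure of the entropic cone [2].

**Proposition 5 (cf. [2,14]).** *Let $w=\mathrm{entw}(Q,\Delta)$.*

1. *Every database satisfying $\Delta$ at scale $N\ge2$ has $\mathrm{ve}(I)=O(N^w\log^2N)$.*
2. *Let $0<w'<w$. For all large $N$, some database satisfying $\Delta$ at scale $N$ has a non-empty set $Z$ of solutions with the following property. Any $T$ covering a fraction $\gamma$ of $Z$ has $|T|\ge\gamma N^{w'-o(1)}$.*

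**Theorem 2.** *The maximum of $\mathrm{mon}(I)$, over databases satisfying $\Delta$ at scale $N$, is $N^{\mathrm{entw}(Q,\Delta)+o(1)}$.*

*Example 5.* For the 5-cycle, take independent uniform bits $z_1,\dots,z_5$, and give the $i$-th variable the value $(z_i,z_{i+1})$, with indices modulo 5. Each atom has entropy $3$. Every order has a bag formed by a vertex and the opposite edge, of entropy $5$. So the exponent is at least $5/3$, which matches the algorithm of [5]. This particular bound also follows from the one for cliques, whereas Th. 2 requires no embedding.

So far each atom has had its own table. The result extends to repeated relation symbols and to unions, with one input for each fact of the database. Recall that a conjunctive query is a *core* if all its endomorphisms are automorphisms. Every union of Boolean conjunctive queries without constants is equivalent to a union of cores, none of which maps homomorphically to another.

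**Corollary 2.** *For such a union of cores $Q_1,\dots,Q_h$, the worst-case monotone complexity of provenance on databases with $N$ facts is $N^{\max_j\mathrm{entw}(Q_j)+o(1)}$, where the widths use the default statistics.*

We turn to factorised representations. Here Th. 1 has no analogue for all databases, since complete tables have very small representations. As in [8], we exclude large products. A database is *$r$-thin* if no table $R_e$ contains a product $A\times A'$ with $|A|,|A'|\ge r$, where $A$ and $A'$ are relations on the two parts of a partition of $e$.

**Proposition 6.** *If $I$ is $r$-thin and $r\ge2$, then $\mathrm{ve}(I)\le(3r)^k\,\mathrm{fact}(I)$.*

**Theorem 3.** *The maximum of $\mathrm{fact}(I)$, over databases satisfying $\Delta$ at scale $N$, is $N^{\mathrm{entw}(Q,\Delta)+o(1)}$.*

## 5 Conclusions and discussion

Variable Elimination, allowed to choose its order solution by solution, is optimal among monotone circuits up to a polylogarithmic factor. This holds for every fixed query and every database (Th. 1). In particular, consulting a table several times saves at most that factor. Entropic width is the exact worst-case exponent both for monotone circuits and for factorised representations (Ths. 2 and 3).

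*Discussion and perspectives.* The rewriting proves that a plan exists; it is not an efficient procedure. Its constants grow very fast with $k$, so the results concern fixed queries. Monotonicity is essential: fast matrix multiplication beats the bound already for triangles.

*On exact summation.* The runs of a plan may overlap. This is harmless for disjunction and maximisation, but a sum would count some solutions twice. For exact sums, Cor. 1 gives a lower bound, and we do not claim a matching upper bound.

# Appendix

## A Section 2

*Proof of Proposition 1.* Fix a plan $T$ and an order. A *factor* has a set of variables and a partial map from their assignments to gates. Initially there is one factor for each atom, mapping $t\in R_e$ to $y_{e,t}$.

At step $i$, gather the factors containing $v_i$. By induction, two variables share a factor exactly when they are adjacent in $G_i$. So the gathered factors have $B_i$ as their set of variables. For each $b\in T$ with domain $B_i$ on which all these factors are defined, build the conjunction of their entries. Replace them by one factor on $B_i\setminus\{v_i\}$. Its entry at $b'$ is the disjunction of the conjunctions built for the $b$ extending $b'$, and is undefined if there are none.

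By induction, an entry is a disjunction over assignments to the variables eliminated into that factor. It ranges over those which, together with the entry's own assignment, satisfy the absorbed atoms and lie in $T$ on the corresponding bags. Hence the conjunction of the final factors computes the part of $\Phi_I$ given by the solutions that this order covers. If a final entry is undefined, that part is empty.

The construction uses $O(|T|)$ gates. Take the disjunction over the $k!$ orders.

For $\mathrm{fact}(I)$, use unions and products instead. Omit the inputs $y_{e,t}$, keeping the test $t\in R_e$, and include the input $v_i\mapsto b(v_i)$ in each product built at step $i$. Distinct factors have disjoint sets of eliminated variables, so these products are legal. ∎

*Proof of Lemma 1.* Let $T$ contain all restrictions of members of the sets $T_{\mathcal A}$. For a solution $x$, the family $\mathcal A_x:=\{B\mid x|_B\in T\}$ is closed under subsets. If it were blocked, the hypothesis would give $B\notin\mathcal A_x$ with $x|_B\in T$, a contradiction. So some order has all its bags in $\mathcal A_x$, and $T$ covers $x$. ∎

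## B Section 3

*Proof of Proposition 2.* Since $\mathcal A$ is closed under subsets, it suffices to add one variable $v$ to a coherent labelling $\ell$ of $B$.

A label of depth $d$ contains at most $k^d$ names, by induction using $1+(k-1)k^d\le k^{d+1}$. Thus $\lfloor\ell\rfloor_{m-1}$ contains at most $(k-1)k^{m-1}<k^m$ names. Choose a name $j$ not among them.

Then $\beta:=(j,\lfloor\ell\rfloor_{m-1})$ meets the three conditions of Def. 5. Moreover $\ell(u)\prec\beta$ for every $u\in B$, so the extension is coherent. ∎

*Proof of Proposition 3.* Suppose $\ell$ is coherent on every atom. We construct an order with all its bags in $\mathcal A$, contradicting that $\mathcal A$ is blocked.

The invariant at step $i$ is that adjacent vertices of $G_i$ have linked labels after truncation to depth $d:=m-i+1$. It holds for $i=1$. Note that $d\ge k+1$ at every step. Write $\ell_d(u):=\lfloor\ell(u)\rfloor_d$, and draw an arc $u\to v$ between vertices of $G_i$ when $\ell_d(u)\prec\ell_d(v)$.

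We claim that there is no directed cycle. Suppose $u_0\to u_1\to\dots\to u_h=u_0$ with $1\le h\le k$. Count nesting levels in a label so that its own name is at level $0$. We show by induction on $p\le h$ that the name of $\ell(u_0)$ occurs at level $p$ in $\ell_d(u_p)$. For $p<h$ we have $p\le d-1$, so this occurrence survives in $\ell_{d-1}(u_p)$. That label is an entry of the environment of $\ell_d(u_{p+1})$, which gives level $p+1$. The case $p=h$ contradicts condition 3 of Def. 5.

Choose as $v_i$ a vertex with no outgoing arc, and let $\rho$ be the environment of $\ell_d(v_i)$. Every neighbour $u$ of $v_i$ is linked to it, so $u\to v_i$. This means $u\in\mathrm{dom}(\rho)$ and $\rho(u)=\ell_{d-1}(u)$. By condition 1, $B_i\in\mathcal A$.

By condition 2, the neighbours of $v_i$ are pairwise linked at depth $d-1$. The edges already in $G_i$ remain linked under truncation. So the invariant holds for $G_{i+1}$. ∎

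## C Section 4

### Proof of Theorem 1

*Proof of Lemma 2.* Start with all colourings. While some set in item 2 is non-empty and has probability less than $\delta$, delete it from $\Omega$. Probabilities always refer to the original distribution.

Once the set for $(g,p)$ has been deleted, it stays empty. So there are at most $SM$ deletions, of total probability at most $SM\delta=q/2$. Item 2 holds at the end. Item 1 holds because each pattern is extended with probability at least $q$. ∎

*Proof of Proposition 4.* A *sunflower* is a family of sets whose pairwise intersections all equal one set, its *kernel*. We use the Erdős–Rado lemma [12]: for $j\ge1$, any family of more than $j!\,(r-1)^j$ sets of size $j$ contains a sunflower with $r$ members.

Put $r':=\lceil q^{-1}\ln(1/\delta)\rceil+1$ and $r:=\Lambda^kr'$. Then $r=O(\log(2S))$.

Suppose that $r$ distinct supports of minimal patterns forcing $g$ have the same size and form a sunflower. Choose one minimal forcing pattern on each. The kernel has at most $\Lambda^k$ labellings, so $r'$ of these patterns have the same restriction $p_0$ to it.

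Outside the kernel, their supports are non-empty and pairwise disjoint. A random colouring agrees with each of these $r'$ remainders independently, with probability at least $q$.

If $\lambda\in\Omega$ extends $p_0$ and $g(y^\lambda)=0$, then $\lambda$ agrees with none of the remainders. The set of such $\lambda$ therefore has probability at most $(1-q)^{r'}<\delta$. By Lemma 2 it is empty. So $p_0$ forces $g$, contradicting minimality.

Summing over the sizes $0,\dots,k$, there are at most $(k+1)!\,r^k$ supports. Each has at most $k$ elements. ∎

*Proof of Lemma 3.* Fix a solution $x$. For each gate, put

$$B_g:=\{v\mid(v,x(v))\in K_g\},\qquad W_g:=\{v\mid(v,x(v))\in L_g\}.$$

Then $B_g\subseteq W_g$ and $x|_{W_g}\in T_{\mathcal A}$. Suppose, for a contradiction, that every $W_g$ belongs to $\mathcal A$.

Let $y^x$ be the input setting exactly the bits $y_{e,x|_e}$ to $1$. For a labelling $\ell$ of a subset of some $W_g$, let $[\ell]$ be the pattern $(v,x(v))\mapsto\ell(v)$.

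*Claim. If $g(y^x)=1$, then $[\ell]$ forces $g$ for every coherent labelling $\ell$ of $B_g$.*

We argue by induction on the circuit. By Prop. 2, extend $\ell$ to a coherent labelling $\ell'$ of $W_g$. We first check that $[\ell']$ forces $g$.

- If $g$ is a constant, it is $1$, and every pattern forces it.
- If $g=y_{e,t}$, then $t=x|_e$, so $e\subseteq W_g$. As $\ell'$ is coherent on $e$, every $\lambda\supseteq[\ell']$ has $y^\lambda_{e,t}=1$.
- If $g=g'\wedge g''$, both arguments accept $y^x$, and $B_{g'},B_{g''}\subseteq W_g$. By induction, the restrictions of $[\ell']$ to these sets force $g'$ and $g''$. So $[\ell']$ forces $g$.
- If $g=g'\vee g''$, apply the same reasoning to an argument that accepts $y^x$.

Now take a minimal sub-pattern of $[\ell']$ forcing $g$. Its support lies in $K_g$, so its variables lie in $B_g$. It is therefore a sub-pattern of $[\ell]$, and $[\ell]$ forces $g$. This proves the claim.

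Let $g$ be the output gate, which accepts $y^x$. Since $B_g\in\mathcal A$, Prop. 2 extends the empty labelling to a coherent labelling $\ell$ of $B_g$. By Lemma 2, some $\lambda\in\Omega$ extends $[\ell]$. The claim gives $\Phi_I(y^\lambda)=1$, contradicting (1). ∎

*Proof of Theorem 1.* The first inequality is Prop. 1. For the second, take a circuit of size $S=\mathrm{mon}(I)$ and a blocked family $\mathcal A$.

If $\mathcal A$ contains all singletons, use the set $T_{\mathcal A}$ of Def. 7. It meets the hypothesis of Lemma 1 by Lemma 3. By Prop. 4,

$$|T_{\mathcal A}|\le\sum_g(1+|L_g|)^k=O\big(S\log^{k^2}(2S)\big).$$

If $\{v\}\notin\mathcal A$ for some $v$, let $T_{\mathcal A}$ consist of the at most $S$ assignments $v\mapsto a$ with $(v,a)\in P$. Take a solution $x$ and an atom $e$ containing $v$. Turning off $y_{e,x|_e}$ in $y^x$ changes the value of $\Phi_I$, so this bit is an input of the circuit. Hence $x|_{\{v\}}\in T_{\mathcal A}$.

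We conclude by Lemma 1. ∎

*Proof of Corollary 1.* Replace $+$ and $\max$ by $\vee$, replace $\times$ by $\wedge$, and replace positive constants by $1$. On inputs in $\{0,1\}$, each new gate tells whether the old gate is positive. The old output is positive exactly when $\Phi_I=1$. Apply Th. 1. ∎

### Proofs for Section 4.3

*Proof of Proposition 5.* (1) Fix a blocked $\mathcal A$, and put $s:=\log N$. Let $U$ be a non-empty set of solutions, and let $\mathbf x$ be uniform on $U$. It satisfies $\Delta$ at scale $s$, so some order has all its bags of entropy at most $ws$. One of them, say $B$, is outside $\mathcal A$.

Let $p$ be the law of $\mathbf x|_B$. By Markov's inequality, $-\log p(\mathbf x|_B)\le ws+1$ with probability at least $1/(ws+1)$. At most $2N^w$ assignments to $B$ satisfy this inequality. Add them to $T_{\mathcal A}$, and remove from $U$ the solutions extending them.

Start from $U=\mathrm{Sol}(I)$, which has size $N^{O(1)}$. After $O(\log^2N)$ rounds, $U$ is empty. Apply Lemma 1.

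(2) Choose $\mathbf x$ and $s$ as in Def. 8 such that every order has a bag of entropy greater than $w's$. We may assume that the probabilities are rational. Indeed, perturb them without changing the support, and increase $s$ slightly. Constraints with $d=0$ depend only on the support, and everything else is preserved by continuity.

Let $n$ be a multiple of their common denominator. Let $Z$ be the set of sequences of $n$ assignments whose empirical distribution is exactly the law of $\mathbf x$. Read each sequence as one assignment of $n$-tuples to $V$, and put $R_e:=Z|_e$. Then $Z\subseteq\mathrm{Sol}(I)$.

We use the standard estimates for type classes [9, Ch. 2]. For a constant $c$ independent of $n$:

- $Z|_B$ has at least $2^{nH(\mathbf x|_B)}/(n+1)^c$ elements;
- for $X\subseteq Y$, an assignment to $X$ has at most $2^{nH(\mathbf x|_Y\mid\mathbf x|_X)}$ extensions in $Z|_Y$.

Thus $I$ satisfies $\Delta$ at every scale $N\ge2^{ns}$. Given $N$, take the largest admissible $n$, so that $2^{ns}=\Omega(N)$.

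Permutations of the $n$ positions act transitively on $Z$. So all fibres of the projection $Z\to Z|_B$ have the same size. If $H(\mathbf x|_B)>w's$, one assignment to $B$ therefore agrees with at most a fraction $(n+1)^c2^{-nw's}$ of $Z$. Every element covered by $T$ extends a member of $T$ with such a domain. Hence $|T|\ge\gamma\,2^{nw's}/(n+1)^c=\gamma N^{w'-o(1)}$. ∎

*Proof of Theorem 2.* The upper bound follows from Props. 1 and 5(1). If $w=0$, the lower bound is trivial. Otherwise apply Prop. 5(2) with $\gamma=1$ and then Th. 1, and let $w'$ tend to $w$. ∎

*Proof of Corollary 2.* For the upper bound, apply Th. 2 to each disjunct and identify inputs that denote the same fact.

For the lower bound, fix $Q_j$ and a database $I$ with one table for each of its atoms. Build a database on $V\times D$. For each atom $e=R(v_1,\dots,v_a)$ and each $t\in R_e$, it has the fact $R((v_1,t(v_1)),\dots,(v_a,t(v_a)))$. Distinct pairs $(e,t)$ give distinct facts.

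The first projection is a homomorphism from this database to $Q_j$. So no other disjunct holds in any sub-database.

If $f$ maps $Q_j$ into a sub-database, composing with the projection gives an automorphism $\sigma$ of $Q_j$. Then $f\circ\sigma^{-1}$ has the form $v\mapsto(v,x(v))$, where $x$ is a solution of $I$ using only selected tuples. Conversely, every such solution gives a homomorphism.

The provenance of the union is thus $\Phi_I$. The new database has at most $|E|$ times as many facts as the largest table of $I$, so Th. 2 applies. ∎

*Proof of Proposition 6.* Take a representation of size $\mathrm{fact}(I)$. For a gate $g$, let $V_g$ be its variables and $\mathrm{In}_g$ its relation, which is non-empty. Put

$$\mathrm{Out}_g:=\{u\in D^{V\setminus V_g}\mid\{u\}\times\mathrm{In}_g\subseteq\mathrm{Sol}(I)\}.$$

Let $\mathrm{val}_g(v)$ be the set of values of $v$ in $\mathrm{In}_g$ if $v\in V_g$, and in $\mathrm{Out}_g$ otherwise. Say that $v$ is *narrow at $g$* if $|\mathrm{val}_g(v)|<r$.

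For each gate $g$, collect the pairs $(v,a)$ such that $a\in\mathrm{val}_{g'}(v)$ and $v$ is narrow at $g'$, where $g'$ is $g$ or an argument of $g$. Put in $T$ all partial assignments formed from these pairs. Each gate contributes at most $(3r)^k$ of them. We show that $T$ is a plan.

Fix a solution $x$ and a parse tree for it, which keeps one argument of each union and both arguments of each product. It has one leaf for each variable. Identify each node with the edge above it, adding a dangling edge above the root.

If $g'$ is an argument of a union $g$, then $\mathrm{In}_{g'}\subseteq\mathrm{In}_g$ and $\mathrm{Out}_g\subseteq\mathrm{Out}_{g'}$. If $g=g'\times g''$, then $\mathrm{In}_g=\mathrm{In}_{g'}\times\mathrm{In}_{g''}$ and $\mathrm{Out}_g\times\mathrm{In}_{g''}\subseteq\mathrm{Out}_{g'}$. These relations have two consequences.

- Along the parse tree, $x|_{V_g}\in\mathrm{In}_g$ and, by induction from the root, $x|_{V\setminus V_g}\in\mathrm{Out}_g$. In particular $x(v)\in\mathrm{val}_g(v)$ for every $v$.
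- The set $\mathrm{val}_g(v)$ can only grow as $g$ moves away from the leaf of $v$. This holds going up, crossing to a sibling, and going down.

So the edges at which $v$ is narrow form a connected set containing the edge of its leaf. Give each node the bag of variables that are narrow at an incident edge. The bags containing $v$ then form a subtree, and the restriction of $x$ to each bag lies in $T$.

Let $u\ne v$ share an atom $e$, and let $g$ be an edge on the path between their leaves. Exactly one of them is in $V_g$, and

$$\mathrm{In}_g|_{e\cap V_g}\times\mathrm{Out}_g|_{e\setminus V_g}\subseteq R_e.$$

By thinness, $u$ or $v$ is narrow at $g$. As $u$ is narrow on the first edge of the path and $v$ on the last, some bag on the path contains both.

We have obtained a tree decomposition of $G_1$. Since $T$ is closed under restriction, the fact stated after Def. 2 shows that $T$ covers $x$. ∎

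*Proof of Theorem 3.* The upper bound follows from Props. 1 and 5(1).

For the lower bound, we may assume $w>0$. Take $I$ and $Z$ from Prop. 5(2), and keep each tuple of each table independently with probability $1/2$. The resulting database $I'$ still satisfies $\Delta$.

Put $\gamma:=2^{-|E|-1}$. The expected fraction of $Z$ that survives is $2\gamma$. So with probability at least $\gamma$, a fraction at least $\gamma$ survives.

Let $c\ge1$ be such that all tables have at most $N^c$ tuples, and put $r:=\lceil3c\log N\rceil$. For each atom and each partition of it, the table contains at most $N^{2cr}$ products of two $r$-element relations. Each survives with probability $2^{-r^2}$. Hence $I'$ fails to be $r$-thin with probability at most $|E|\,2^k\,2^{-r^2/3}$, which tends to $0$.

For large $N$, some $I'$ therefore has both properties. Props. 5(2) and 6 give

$$\mathrm{fact}(I')\ge\frac{\mathrm{ve}(I')}{(3r)^k}\ge N^{w'-o(1)}.$$

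Letting $w'$ tend to $w$ completes the proof. ∎
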